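\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\bB{\mathbb B}
\def\bH{\mathbb H}
\def\bR{\mathbb R}
\def\cC{\mathcal C}
\def\cD{\mathcal D}

\begin{document}

\title[H\"older maps at the critical exponent]
{H\"older maps into Heisenberg groups\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 53C17; Secondary 43A80, 49Q15}
\keywords{Heisenberg group, H\"older maps, currents, velocity averaging}

\begin{abstract}
We prove that Gromov's obstruction to H\"older embeddings into the
Heisenberg group $\bH^n$ holds at the critical exponent $(n+1)/(n+2)$,
and even when the modulus of continuity is multiplied by a small power
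of a logarithm. On $\bH^1$ this decides the case left between the
theorems of Z\"ust and of Wenger and Young: $2/3$-H\"older discs factor
through trees. In the other direction, every closed Lipschitz curve in
$\bH^1$ bounds a disc with modulus of continuity $r^{2/3}\log^3(1/r)$.
\end{abstract}

\maketitle

\section{Introduction}

The Heisenberg group $\bH^n$ with its Carnot--Carath\'eodory distance is
homeomorphic to $\bR^{2n+1}$, but the two metrics are very different.
Gromov proposed in \cite{gromov} to measure this difference by H\"older
exponents. The identity map from $\bR^{2n+1}$ to $\bH^n$ is locally
$1/2$-H\"older, and he showed that no open subset of $\bR^{n+1}$ embeds
in $\bH^n$ with a H\"older exponent strictly larger than
$$
\alpha:=\frac{n+1}{n+2}.
$$

The same number has since appeared for maps which need not be injective.
Z\"ust \cite{zust-tree} proved that a map from a disc to $\bH^1$ with
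exponent larger than $2/3$ factors through a tree. Haj{\l}asz, Mirra and
Schikorra \cite{HMS} showed in every dimension that some $n$-spheres in
$\bH^n$ cannot be filled with an exponent larger than $\alpha$. On the
other side, Wenger and Young \cite{WY} discovered that every closed
Lipschitz curve in $\bH^1$ can be filled with any exponent smaller than
$2/3$.

These results leave the exponent $\alpha$ itself undecided, and for a
common reason. The obstructions come down to dividing the domain into
cubes of side $r$, each of which contributes $O(r^{(n+2)\gamma})$ when
the map is $\gamma$-H\"older. The total tends to zero if $\gamma>\alpha$,
but it is only bounded if $\gamma=\alpha$. The construction of \cite{WY}
loses a constant factor at each subdivision, and so it does not reach
the critical exponent either.

Here we settle the critical case. We write $\cC^{\alpha,\kappa}$ for the
class of maps into $\bH^n$ with modulus of continuity
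$O(r^\alpha\log^\kappa(1/r))$, so that $\kappa=0$ gives the
$\alpha$-H\"older maps, and we put $Q_0=[0,1]^{n+1}$. For each $n\geq1$
we find $\kappa_n>0$ such that the following statements hold
(in the first three, $0\leq\kappa<\kappa_n$):

\begin{description}
\item[(R1)]
Every map of class $\cC^{\alpha,\kappa}$ on $Q_0$ sends $\partial Q_0$
to the zero current.

\item[(R2)]
No map of class $\cC^{\alpha,\kappa}$ on a non-empty open subset of
$\bR^k$, $k\geq n+1$, is injective. In particular Gromov's bound is not
attained.

\item[(R3)]
If $n=1$, every map of class $\cC^{2/3,\kappa}$ on a compact convex
subset of $\bR^k$ factors through a topological tree.

\item[(R4)]
There is a Lipschitz map $\partial Q_0\to\bH^n$ which defines a non-zero
current and has an extension of class $\cC^{\alpha,3}$ to $Q_0$.

\item[(R5)]
If $n=1$, every Lipschitz map $\partial Q_0\to\bH^1$ has an extension of
class $\cC^{2/3,3}$ to $Q_0$.
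\end{description}

By (R1) and (R4), the extension theorem of Wenger and Young is false at
the exponent $2/3$, and by (R5) it becomes true after a logarithmic
correction. Thus the threshold for filling spheres is $r^\alpha$ times a
positive and finite power of $\log(1/r)$. We do not determine the best
power, and we do not address the existence of embeddings with exponents
between $1/2$ and $\alpha$.

To prove (R1) we attach to each dyadic cube a vector of two moments. At
the critical exponent the densities of these vectors form a bounded
martingale, which is almost constant on suitable scales. The main new
estimate, Proposition \ref{prop_key}, says that an almost constant
density must be small. Its proof adapts the idea behind the velocity
averaging lemmas of kinetic theory \cite{GLPS}. Orthogonality between
scales also produces logarithmic gains in the work of Berdnikov, Guth
and Manin on degrees of Lipschitz maps \cite{BGM}. For (R4) and (R5) we
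follow the scheme of \cite{WY}, in which a filling is built from ever
smaller holes. We choose the holes according to the refinement equation
of a box spline, and this removes the loss at each subdivision.

Section \ref{sec_prelim} fixes the notation and recalls how forms are
integrated along H\"older maps. Section \ref{sec_classes} introduces the
critical classes and contains the proofs of (R4) and (R5). Results (R1),
(R2) and (R3) are obtained in Section \ref{sec_vanishing}.

\medskip

\emph{Convention:} The letter $C$ stands for positive constants whose
value is unimportant. In statements about normalised maps (see
Subsection \ref{subsec_currents}) they depend only on $n$ and on the
fixed exponent $\gamma$. Differential forms are smooth and may be
complex valued.

\section{Preliminaries}
\label{sec_prelim}

This section collects the facts about the group and about H\"older maps
which are used later.

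\subsection{The group $\bH^n$}

We write the points of $\bH^n=\bR^{2n+1}$ as $(z,t)$ with
$z=(x,y)\in\bR^n\times\bR^n$. The product and the dilations are
$$
(z,t)(\tilde z,\tilde t)=
\big(z+\tilde z,\ t+\tilde t+\tfrac12(x\cdot\tilde y-y\cdot\tilde x)\big),
\qquad \delta_s(z,t)=(sz,s^2t).
$$
We also use the coordinates $(x,y,\tau)$, where
$\tau=t+\frac12x\cdot y$. The contact form
$$
\theta=dt-\tfrac12\sum_j(x_jdy_j-y_jdx_j)=d\tau-\sum_jx_jdy_j
$$
is left-invariant and $d\theta=-\omega$ with
$\omega=\sum_jdx_j\wedge dy_j$. We set $y'=(y_2,\ldots,y_n)$,
$dy'=dy_2\wedge\cdots\wedge dy_n$ and $dy=dy_1\wedge dy'$; if $n=1$ there
is no variable $y'$ and $dy'=1$. Note that
\begin{equation}\label{eq_contact}
\theta\wedge dy'=d\tau\wedge dy'-x_1\,dy .
\end{equation}

The Carnot--Carath\'eodory distance $d$ is the infimum of the lengths of
the projections to $\bR^{2n}$ of curves on which $\theta$ vanishes. It
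is left-invariant, $\delta_s$ multiplies it by $s$, and $d(0,(z,t))$ is
comparable with $|z|+|t|^{1/2}$. On bounded sets it dominates a multiple
of the Euclidean distance. A linear symplectic map $U$ gives a
bi-Lipschitz automorphism $(z,t)\mapsto(Uz,t)$, which is an isometry when
$U$ is a rotation of the $(x_1,y_1)$-plane. These automorphisms, the
dilations and the left translations are affine in the coordinates
$(z,t)$. The words `affine' and `Euclidean' always refer to these
coordinates.

If $g\in C^1(\bR^n)$ has bounded second derivatives, we denote by
$\Lambda_g(y)$ the point with coordinates
$(x,y,\tau)=(\nabla g(y),y,g(y))$. The form $\theta$ vanishes on the
image of every segment under $\Lambda_g$, hence
\begin{equation}\label{eq_graph}
d(\Lambda_g(y),\Lambda_g(\tilde y))\leq
(1+\|D^2g\|_\infty)\,|y-\tilde y| .
\end{equation}

\subsection{The boundary currents $S_Q$}
\label{subsec_currents}

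We fix once and for all $\gamma$ with $\frac n{n+1}<\gamma<\alpha$, and we
put
$$
\nu:=(n+1)\gamma-n>0,\qquad \mu:=\nu/\gamma\in(0,1).
$$
Let $\cD_k$ be the set of dyadic subcubes of $Q_0$ of side $2^{-k}$. We
triangulate each of them in the standard way, according to the order of
the coordinates; these triangulations agree on common faces.

Let $\varphi:Q_0\to\bH^n$ be $\gamma$-H\"older. Let $\varphi_j$ be the map
which agrees with $\varphi$ at the vertices of the cubes of $\cD_j$ and
is affine on each simplex. For a dyadic cube $Q$ and an $n$-form $\eta$
on $\bH^n$ we set
$$
S_Q(\eta)=S_Q^\varphi(\eta):=
\lim_{j\to\infty}\int_{\partial Q}\varphi_j^*\eta,
\qquad S:=S_{Q_0}.
$$
This is the integral of Young \cite{young} for $n=1$, and that of Z\"ust
\cite{zust-forms} in general; see also \cite{HMS}. We prove the
properties that we need, including the existence of the limit.

We call $\varphi$ \emph{normalised} if $\varphi(0)=0$ and
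$d(\varphi(u),\varphi(v))\leq|u-v|^\gamma$ on $Q_0$. All normalised maps,
and their interpolations $\varphi_j$, take values in a fixed closed
Euclidean ball $\bB$ of radius $R$ centred at $0$. We write $\|\eta\|$ for
the supremum of $|\eta|$ on $\bB$.

The general case reduces to the normalised one. Let
$Q=u_Q+2^{-k}Q_0\in\cD_k$ and let $s>0$ satisfy
\begin{equation}\label{eq_s}
d(\varphi(u),\varphi(v))\leq s\,(2^k|u-v|)^\gamma,\qquad u,v\in Q .
\end{equation}
Let $\Phi_Q$ be the affine map $w\mapsto\varphi(u_Q)\,\delta_s(w)$ of
$\bH^n$. Then $\varphi^Q(u):=\Phi_Q^{-1}\varphi(u_Q+2^{-k}u)$ is
normalised. Interpolation commutes with affine maps, so
\begin{equation}\label{eq_rescale}
S^\varphi_Q(\eta)=S^{\varphi^Q}(\Phi_Q^*\eta).
\end{equation}

\begin{lemma}\label{lem_currents}
Let $\varphi$ be normalised and let $\eta$ be an $n$-form defined near
$\bB$.
\begin{enumerate}
\item The limit $S(\eta)$ exists. For $j\geq0$ and $0<\lambda\leq1$,
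\begin{align}
\Big|S(\eta)-\int_{\partial Q_0}\varphi_j^*\eta\Big|
&\leq C2^{-j\nu}\|d\eta\|,\label{eq_approx}\\
|S(\eta)|&\leq C\|d\eta\|,\label{eq_flat}\\
|S(\eta)|&\leq C\big(\lambda^{\mu-1}\|\eta\|+\lambda^\mu\|d\eta\|\big).
\label{eq_interp}
\end{align}
\item We have $S(\eta)=0$ if $\eta$ is closed, if $\eta$ vanishes near
$\varphi(\partial Q_0)$, or if $\eta$ has the form $\theta\wedge\beta$ or
$\omega\wedge\beta$.
\item For every $k$ we have $S=\sum_{Q\in\cD_k}S_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Euclidean terms, $|D\varphi_j|\leq C2^{j(1-\gamma)}$ and
$|\varphi_j-\varphi|\leq C2^{-j\gamma}$. Stokes' theorem for the linear
homotopy between $\varphi_j$ and $\varphi_{j+1}$ gives
$$
\Big|\int_{\partial Q_0}(\varphi_{j+1}^*\eta-\varphi_j^*\eta)\Big|
\leq C2^{jn(1-\gamma)}2^{-j\gamma}\|d\eta\|=C2^{-j\nu}\|d\eta\| .
$$
This proves the convergence and \eqref{eq_approx}. Taking $j=0$ and using
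$\int_{\partial Q_0}\varphi_0^*\eta=\int_{Q_0}\varphi_0^*d\eta$ we get
\eqref{eq_flat}. For \eqref{eq_interp} we choose $j$ with $2^{-j\gamma}$
comparable with $\lambda$, and we bound the integral in \eqref{eq_approx}
by $C2^{jn(1-\gamma)}\|\eta\|\leq C\lambda^{\mu-1}\|\eta\|$.

The first two cases of (2) follow from \eqref{eq_flat} and from the
uniform convergence of $\varphi_j$. Next, consider one simplex of
generation $j$. After a left translation, its vertices are mapped to
points with $|z|\leq C2^{-j\gamma}$ and $|t|\leq C2^{-2j\gamma}$.
Therefore $|\varphi_j^*\theta|\leq C2^{j(1-2\gamma)}$, and
$$
|\varphi_j^*(\theta\wedge\beta)|\leq
C2^{j(1-2\gamma)}2^{j(n-1)(1-\gamma)}\|\beta\|=C2^{-j\nu}\|\beta\|.
$$
Hence $S(\theta\wedge\beta)=0$. The last case follows from
$\omega\wedge\beta=-d(\theta\wedge\beta)-\theta\wedge d\beta$. Finally,
(3) holds because interior faces cancel.
\end{proof}

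If $\varphi$ is Lipschitz on $\partial Q_0$, the linear homotopy between
$\varphi_j$ and $\varphi$ shows in the same way that $S(\eta)$ is the
usual integral $\int_{\partial Q_0}\varphi^*\eta$.

\section{Critical classes and fillings}
\label{sec_classes}

We now define the classes of maps under study and construct fillings in
them.

\subsection{The classes $\cC^{\alpha,\kappa}$}

\begin{definition}
Let $\kappa\geq0$ and $\varpi_\kappa(r)=r^\alpha\log^\kappa(e+1/r)$. For a
compact set $E\subset\bR^k$, the class $\cC^{\alpha,\kappa}(E)$ consists of
the maps $\varphi:E\to\bH^n$ such that, for some constant $L$,
$$
d(\varphi(u),\varphi(v))\leq L\,\varpi_\kappa(|u-v|),
\qquad u,v\in E,\ u\neq v .
$$
On an open set we require this on each compact subset.
\end{definition}

These classes are preserved by composition with Lipschitz maps on either
side. If a convex polytope is divided into finitely many convex
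polytopes, a map which belongs to the class on each of them belongs to it
on the union. Every map in $\cC^{\alpha,\kappa}(Q_0)$ is
$\gamma$-H\"older, so its currents $S_Q$ are defined.

\subsection{Examples from box splines}

We choose $\xi_1,\ldots,\xi_{n+2}\in\bR^n$ such that any $n$ of them are
linearly independent and $\sum_i|\xi_i|\leq2$. Let $B$ be the density of
the image of Lebesgue measure on $[-\frac12,\frac12]^{n+2}$ under
$\sigma\mapsto\sum_i\sigma_i\xi_i$. This is a box spline \cite{BHR}. It is
supported in $[-1,1]^n$ and $\int B=1$. Dividing the cube into
$2^{n+2}$ equal cubes, we obtain
\begin{equation}\label{eq_refine}
B(y)=\sum_{l=1}^{2^{n+2}}\tfrac14B\big(2(y-v_l)\big),
\end{equation}
where the $v_l\in[-\frac12,\frac12]^n$ are the points
$\frac14\sum_i\pm\xi_i$, listed with multiplicity.

For $i\neq j$, the derivative $\partial_{\xi_i}\partial_{\xi_j}B$ is a
second difference of the density associated with the remaining $n$
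vectors, and that density is bounded. Each $\xi_i$ is a linear
combination of the other vectors, so these derivatives span all second
derivatives. Thus $B$ is $C^1$ with bounded second derivatives.

Let $K=[-1,1]^n\times[0,1]$ and fix $a\in\bR$. With a cube
$D=c+h[-1,1]^n$ we associate the function $b_D(y)=ah^2B((y-c)/h)$. For
$g\in C^1(\bR^n)$ with bounded second derivatives we define
$$
\Sigma[g,D]:\partial K\to\bH^n,\qquad
\Sigma[g,D](u,\sigma)=\Lambda_{g+\sigma b_D}(c+hu).
$$
Both $b_D$ and $\nabla b_D$ vanish outside the interior of $D$, so this
map does not depend on $\sigma$ on the lateral faces of $K$. By
\eqref{eq_graph} it is Lipschitz, with constant at most
$Ch(1+|a|+\|D^2g\|_\infty)$.

\begin{proposition}\label{prop_fill}
Each map $\Sigma[g,D]$ has an extension in $\cC^{\alpha,3}(K)$.
\end{proposition}

\begin{proof}
The constants may depend on $a$ and on the initial pair $(g,D)$.

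\emph{Subdivision of the spheres.} By \eqref{eq_refine} we have
$b_D=\sum_lb_{D_l}$, where $D_l\subset D$ is the cube with centre $c+hv_l$
and half the side of $D$. Put $g_l=g+b_{D_1}+\cdots+b_{D_l}$ and
$g_0=g$. We call the $2^{n+2}$ pairs $(g_{l-1},D_l)$ the children of
$(g,D)$, and we iterate. The norm $\|D^2b_D\|_\infty$ does not depend on
the cube. Hence, in generation $k$, the functions have second
derivatives bounded by $C(1+k)$ and the cubes have side $C2^{-k}$. We set
$$
L_k=(1+k)2^{-k}.
$$

Let $(g,D)$ now be a pair of generation $k$. The map
\begin{equation}\label{eq_slab}
\partial K\ni(u,\sigma)\longmapsto
\Lambda_{g_{l-1}+\sigma b_{D_l}}(c+hu)
\end{equation}
is joined to $\Sigma[g_{l-1},D_l]$ by a $CL_k$-Lipschitz homotopy.
Indeed, we interpolate linearly between the parametrisations of $D$ and
$D_l$. All intermediate cubes contain $D_l$, so the maps remain
independent of $\sigma$ on the lateral faces, and \eqref{eq_graph} applies
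on each face.

\emph{Subdivision of the domain.} Let $\rho=2^{1/\alpha}$, so that
$\rho>2$ and $\rho^{n+1}=2^{n+2}$. Let
$$
T=[0,1]\times[0,\rho]\times\cdots\times[0,\rho^n],
$$
identified with $K$ by an increasing affine change of each coordinate.
Cutting the last side into $2^{n+2}$ equal parts divides $T$ into slabs,
each of which is similar to $T$ with ratio $1/\rho$.

We construct \emph{tiles}. A tile is the image of $T$ under a given
orientation-preserving similarity, labelled with a pair $(g,D)$, and
$\varphi$ is equal to $\Sigma[g,D]$ on its boundary. The tile of
generation $0$ is $T$. Given a tile of generation $k$, we cut it into its
slabs, and on the $l$-th cut we set $\varphi=\Lambda_{g_l}(c+hu)$. On the
boundary of the $l$-th slab, $\varphi$ is then the map \eqref{eq_slab}. We
shrink this slab about its centre by the factor $1-\varepsilon_k$, where
$\varepsilon_k=(k+2)^{-2}$. The result is a tile of generation $k+1$,
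with label $(g_{l-1},D_l)$. Since $\sum\varepsilon_k<\infty$, the tiles of
generation $k$ have diameter comparable with $\rho^{-k}$. They are
pairwise disjoint.

It remains to fill the collar between a slab and its tile. The slab is
identified with $K$ in two ways, through its coordinates and through its
similarity with $T$. They differ by one of the finitely many
orientation-preserving affine automorphisms of $K$. On the sphere
$\partial K$ such a map has degree one, so it is Lipschitz homotopic to
the identity. Together with the homotopy found above, this gives a
$CL_k$-Lipschitz homotopy on $\partial K\times[0,1]$ between the outer and
the inner boundary values. We transfer it radially to the collar. There
$\varphi$ has Lipschitz constant at most
\begin{equation}\label{eq_collar}
CL_k\,\rho^k/\varepsilon_k\leq C(1+k)^3(\rho/2)^k .
\end{equation}

The values assigned inside a tile of generation $k$ lie in a set of
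diameter at most $C\sum_{j\geq k}L_j\leq CL_k$. Hence $\varphi$ extends by
continuity to the points which belong to tiles of every generation.

\emph{The modulus of continuity.} Let $u\neq v$ in $T$ and choose
$k\geq0$ with $\rho^{-k}$ comparable with $|u-v|$. The segment $[u,v]$
meets a bounded number of tiles of generation $k$, each along a
subsegment. The rest of it lies in collars of earlier generations. By
\eqref{eq_collar},
$$
d(\varphi(u),\varphi(v))\leq CL_k+C(1+k)^3(\rho/2)^k|u-v|
\leq C(1+k)^32^{-k}.
$$
As $2^{-k}=\rho^{-k\alpha}$, this is at most $C\varpi_3(|u-v|)$.
\end{proof}

Take $g=0$, $a=1$ and $D=[-1,1]^n$. Only the face $\sigma=1$ contributes
to the integral of $\Sigma[0,D]^*(\tau\,dy)$ over $\partial K$, and this
integral equals $\pm\int B=\pm1$. Identifying $K$ with $Q_0$, we obtain
(R4):

\begin{corollary}\label{cor_example}
There is $\varphi\in\cC^{\alpha,3}(Q_0)$ which is Lipschitz on
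$\partial Q_0$ and satisfies $S\neq0$.
\end{corollary}

\subsection{Closed curves in $\bH^1$}

For $n=1$ the preceding examples generate all closed curves, and this
gives (R5).

\begin{theorem}\label{thm_extension}
Let $n=1$. Every Lipschitz map $\partial Q_0\to\bH^1$ has an extension in
$\cC^{2/3,3}(Q_0)$.
\end{theorem}

\begin{proof}
We call two Lipschitz paths \emph{equivalent} if they are joined by a
homotopy of class $\cC^{2/3,3}$ with fixed endpoints. This is an
equivalence relation compatible with concatenation. It includes Lipschitz
homotopy, in particular reparametrisation and the cancellation of a path
with its reverse. If the loop defined by a Lipschitz map on the boundary
of a rectangle is equivalent to a constant, then the map extends to the
rectangle in the class $\cC^{2/3,3}$: one inserts a reparametrisation in
a collar. So we have to show that all Lipschitz loops are equivalent to
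constants.

\emph{Step 1.} By a spline we mean a $C^1$ function, on an interval with
integer endpoints, which is a polynomial of degree at most two between
consecutive integers. Take $\xi_1=\xi_2=\xi_3=2/3$. For $D=[i,i+3]$, the
function $b_D$ is then a spline whose second derivative takes successive
values proportional to $1,-2,1$.

Suppose that two splines $g,\tilde g$ on the same interval agree to first
order at both ends. The successive values of $(\tilde g-g)''$ have zero
sum and zero first moment. Thus $\tilde g-g$ is a linear combination of
such functions $b_D$, with each $D$ inside the interval. Adding the terms
one at a time and using Proposition \ref{prop_fill}, we see that the paths
$\Lambda_g$ and $\Lambda_{\tilde g}$ are equivalent.

\emph{Step 2.} Let $\Gamma$ be the cocompact lattice generated by the
points $(x,y,t)=(0,1,0)$ and $(1,1,0)$. An \emph{edge} is a left translate,
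by an element of $\Gamma$, of the segment from $0$ to one of the two
generators. It is a path $\Lambda_g$ over an interval $[i,i+1]$, with
$g''=0$ or $g''=1$.

Consider a loop made of edges and reversed edges. Choose a point $o$ whose
coordinate $y$ is an integer smaller by at least $2$ than those of all the
vertices. The values of $g''$ on two consecutive unit intervals can be
used to prescribe $g$ and $g'$ at the right end. So each vertex $w$ is
joined to $o$ by a path $c_w=\Lambda_g$, going from $o$ to $w$, with $g$ a
spline. If an edge goes from $w$ to $\tilde w$, then $c_w$ followed by
this edge is equivalent to $c_{\tilde w}$ by Step 1. Hence the loop is
equivalent to a constant.

\emph{Step 3.} Let $c:[0,1]\to\bH^1$ be a Lipschitz loop, with
$c(0)=c(1)=0$ after a translation. The lattices
$\Gamma_j=\delta_{2^{-j}}\Gamma$ increase with $j$, and an edge of
$\Gamma_j$ is the union of two edges of $\Gamma_{j+1}$. We divide
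$[0,1]\times(0,1]$ into the rectangles
$$
W_{j,i}=[i2^{-j},(i+1)2^{-j}]\times[2^{-j-1},2^{-j}],
\qquad j\geq0,\quad 0\leq i<2^j .
$$
We send each vertex $(i2^{-j},2^{-j})$ to a point of $\Gamma_j$ nearest to
$c(i2^{-j})$. We fix a word in the generators for each element of
$\Gamma$, the empty word for the identity. With these words we map the top
side of $W_{j,i}$ to an edge path of $\Gamma_j$ and its vertical sides to
edge paths of $\Gamma_{j+1}$, spending equal time on each edge of a path.
Only finitely many words occur, because $c$ is Lipschitz. Therefore, up
to translations and scaling, only finitely many maps on
$\partial W_{j,i}$ occur. We extend each of them by Step 2, and we set
$\varphi(u_1,0)=c(u_1)$.

The resulting map is constant on the other three sides of $Q_0$, and
$d(\varphi(u),c(u_1))\leq Cu_2$. If $u$ and $v$ lie in $W_{j,i}$ or in
rectangles touching it, then
$$
d(\varphi(u),\varphi(v))\leq C2^{-j}\varpi_3(2^j|u-v|)
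\leq C\varpi_3(|u-v|).
$$
For all other pairs $\max(u_2,v_2)\leq C|u-v|$, and so
$d(\varphi(u),\varphi(v))\leq C|u-v|$. Thus $c$ is equivalent to a
constant.
\end{proof}

\section{Moments, fronts and the vanishing of boundary currents}
\label{sec_vanishing}

We return to arbitrary $n\geq1$ and establish (R1), (R2) and (R3).

\subsection{First properties of the moments}

For a $\gamma$-H\"older map $\varphi$ and a dyadic cube $Q$ we define
$$
M(Q)=(M_1(Q),M_2(Q)):=
\big(S_Q(\tfrac12x_1^2\,dy),\ S_Q(x_1y_1\,dy)\big)\in\bR^2 .
$$
By \eqref{eq_contact} and Lemma \ref{lem_currents}(2),
\begin{equation}\label{eq_M2}
S_Q(x_1\,dy)=0,\qquad M_2(Q)=S_Q(y_1\,d\tau\wedge dy').
\end{equation}
Since $S_Q$ vanishes on closed forms, it follows that
$$
S_Q(\eta)=c_1M_1(Q)+c_2M_2(Q)
\quad\mbox{whenever}\quad
d\eta=(c_0+c_1x_1+c_2y_1)\,dx_1\wedge dy .
$$
This formula and Lemma \ref{lem_currents} give the following properties.
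\begin{enumerate}
\item $M$ is additive under dyadic subdivision.
\item $M$ does not change when $\varphi$ is composed with a left
translation, and it is multiplied by $s^{n+2}$ when $\varphi$ is composed
with $\delta_s$.
\item When $\varphi$ is composed with a rotation of the $(x_1,y_1)$-plane,
$M$ undergoes the same rotation.
\item If $\varphi$ is normalised, then $|M(Q_0)|\leq C$.
\end{enumerate}

The \emph{front} of $\varphi$ is the image of $\varphi(\partial Q_0)$ under
the projection $(x,y,\tau)\mapsto(y,\tau)$. The moments $M_2$ control the
forms $A\,dy$ which come from this projection. To state this, we set
$$
E_J:=\sum_{Q\in\cD_J}|M_2(Q)|+2^{-J\nu},\qquad J\geq0 .
$$

\begin{lemma}\label{lem_front}
Let $\varphi$ be normalised and let $A=A(y,\tau)$ be smooth. For every
$J\geq0$,
$$
|S(A\,dy)|\leq C\,\|A\|_{C^2(\bR^{n+1})}\,E_J .
$$
\end{lemma}

\begin{proof}
The form
$\Omega:=dy_1\wedge d\tau\wedge dy'=dy_1\wedge\theta\wedge dy'$ is
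left-invariant and $\delta_s^*\Omega=s^{n+2}\Omega$. We have
$d(A\,dy)=f\Omega$, where $f=-\partial_\tau A$ is viewed as a function on
$\bH^n$. For $Q\in\cD_J$ put $f_Q=f(\varphi(u_Q))$ and
$$
\eta_Q=A\,dy-f_Q\,y_1\,d\tau\wedge dy',
\qquad\mbox{so that}\quad d\eta_Q=(f-f_Q)\Omega .
$$
Condition \eqref{eq_s} holds with $s=2^{-J\gamma}$, and $\Phi_Q(\bB)$ lies
within Euclidean distance $Cs$ of $\varphi(u_Q)\in\bB$. Hence
$\|d\Phi_Q^*\eta_Q\|\leq Cs^{n+3}\|A\|_{C^2}$. From \eqref{eq_rescale},
\eqref{eq_flat} and \eqref{eq_M2} we get
$$
|S_Q(A\,dy)-f_QM_2(Q)|\leq C2^{-J\gamma(n+3)}\|A\|_{C^2}.
$$
We sum over the $2^{J(n+1)}$ cubes and note that
$\gamma(n+3)-(n+1)=\nu+2\gamma-1>\nu$.
\end{proof}

\subsection{An averaging estimate}

The central point is that $M_1$ is controlled by the same quantity.

\begin{proposition}\label{prop_key}
There is $p=p(n,\gamma)>1$ such that, for every normalised map and every
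$J\geq0$,
$$
|M_1(Q_0)|^p\leq CE_J .
$$
\end{proposition}

We first describe the mechanism informally. The distribution
$\psi\mapsto S(x_1^2\,\psi(y,\tau)\,dy)$ has total mass $2M_1(Q_0)$ and is
supported on the front, which is a null set of $\bR^{n+1}$. The current $S$
is closed and annihilates $\theta$. This is a transport equation for the
operator $\partial_{y_1}+x_1\partial_\tau$, in which $x_1$ acts as a
velocity. Our distribution is an average in this velocity. It therefore
gains regularity, apart from a term to which Lemma \ref{lem_front}
applies, and a regular distribution has no mass on a null set.

\begin{proof}[Proof of Proposition \ref{prop_key}]
We use three parameters, to be chosen at the end: $\epsilon\in(0,1]$ and
integers $I,j\geq0$.

\emph{Localisation to the front.} The front is covered by
$C\epsilon^{-n/\gamma}$ Euclidean balls of radius $\epsilon$. Its
$3\epsilon$-neighbourhood thus has volume at most
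$C\epsilon^{n+1-n/\gamma}=C\epsilon^\mu$. So there is a function
$\psi=\psi(y,\tau)\in C_c^\infty(\bR^{n+1})$, equal to $1$ near the front,
with
$$
0\leq\psi\leq1,\qquad\|\psi\|_{L^1}\leq C\epsilon^\mu,\qquad
\|\psi\|_{C^3}\leq C\epsilon^{-3}.
$$
All the Fourier multipliers below act in the two variables $(y_1,\tau)$
only, with dual variables $\zeta=(\zeta_1,\zeta_2)$, and we write
$D=-\sqrt{-1}\,(\partial_{y_1},\partial_\tau)$. Take
$\chi\in C_c^\infty(\bR^2)$ equal to $1$ near $0$, and put
$$
\psi_I=\chi(2^{-I}D)\psi,\qquad P_i=\chi(2^{-i}D)-\chi(2^{1-i}D).
$$
Then $\psi=\psi_I+\sum_{i>I}P_i\psi$, with convergence in $C^1$. By Lemma
\ref{lem_currents},
\begin{equation}\label{eq_split}
2M_1(Q_0)=S(x_1^2\psi\,dy)
=S(x_1^2\psi_I\,dy)+\sum_{i>I}S(x_1^2P_i\psi\,dy).
\end{equation}

\emph{Low frequencies.} We have $\|d(x_1^2\psi_I\,dy)\|\leq C2^I$ and
$$
|\psi_I(y,\tau)|\leq H(y'):=
C2^{2I}\int_{\bR^2}\psi(\tilde y_1,y',\tilde\tau)\,d\tilde y_1d\tilde\tau .
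$$
On each of the $C2^{jn}$ simplices of $\partial Q_0$, the map
$y\circ\varphi_j$ is affine with values in $[-R,R]^n$. It is either
injective or has zero Jacobian. By a change of variables, the integral of
$\varphi_j^*(x_1^2\psi_I\,dy)$ over the simplex has modulus at most
$R^2\int_{[-R,R]^n}H(y')\,dy\leq C2^{2I}\epsilon^\mu$. Now
\eqref{eq_approx} gives
\begin{equation}\label{eq_low}
|S(x_1^2\psi_I\,dy)|\leq C\big(2^{jn+2I}\epsilon^\mu+2^{I-j\nu}\big).
\end{equation}

\emph{High frequencies.} We divide $x_1^2$ by the symbol of the transport
operator. Let $\vartheta$ be smooth and homogeneous of degree $0$ on
$\bR^2\setminus\{0\}$, equal to $1$ where $|\zeta_1|\leq2R|\zeta_2|$ and
to $0$ where $|\zeta_1|\geq3R|\zeta_2|$. For $|x_1|\leq3R/2$ and
$\zeta\neq0$ we set
$$
q(x_1,\zeta)=\vartheta(\zeta)\frac{x_1\zeta_2-\zeta_1}{\zeta_2^2}
+(1-\vartheta(\zeta))\frac{x_1^2}{\zeta_1+x_1\zeta_2},
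\qquad
q_0(\zeta)=\vartheta(\zeta)\frac{\zeta_1^2}{\zeta_2^2}.
$$
The denominators do not vanish on the supports of the corresponding
cut-offs. So $q$ and $q_0$ are smooth and homogeneous in $\zeta$, of
degrees $-1$ and $0$, and
$$
x_1^2=(\zeta_1+x_1\zeta_2)\,q(x_1,\zeta)+q_0(\zeta).
$$
Consequently the functions $G_i=-\sqrt{-1}\,q(x_1,D)P_i\psi$ of
$(x_1,y,\tau)$ and $A_i=q_0(D)P_i\psi$ of $(y,\tau)$ satisfy
$$
x_1^2P_i\psi=(\partial_{y_1}+x_1\partial_\tau)G_i+A_i .
$$
By \eqref{eq_contact} this can be written, near $\bB$, as
\begin{equation}\label{eq_identity}
x_1^2P_i\psi\,dy=d(G_i\,dy')-\partial_\tau G_i\,\theta\wedge dy'
-\eta_i+A_i\,dy,
\end{equation}
where $\eta_i=\partial_{x_1}G_i\,dx_1\wedge dy'$. The current $S$
annihilates the first two terms on the right.

The convolution kernel of $\partial_{x_1}q(x_1,D)P_i$ is
$2^{-i}2^{2i}F_{x_1}(2^i\,\cdot)$, where $F_{x_1}$ does not depend on $i$
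and stays in a bounded subset of the Schwartz space of $\bR^2$. As
$|\psi|\leq1$, we get
$$
|\partial_{x_1}G_i|\leq C2^{-i},\qquad
|\partial_{y_1}\partial_{x_1}G_i|+|\partial_\tau\partial_{x_1}G_i|\leq C .
$$
Derivatives in $y'$ do not occur in $d\eta_i$, because of the factor
$dy'$. Hence $\|\eta_i\|\leq C2^{-i}$ and $\|d\eta_i\|\leq C$, uniformly in
$\epsilon$. Estimate \eqref{eq_interp} with $\lambda=2^{-i}$ yields
$$
|S(\eta_i)|\leq C2^{-i\mu}.
$$
The kernel of $q_0(D)P_i$ has integral zero and first absolute moment
$C2^{-i}$. Thus $\|A_i\|_{C^2}\leq C2^{-i}\|\psi\|_{C^3}$, and Lemma
\ref{lem_front} gives $|S(A_i\,dy)|\leq C2^{-i}\epsilon^{-3}E_J$.

\emph{Choice of the parameters.} Combining these bounds with
\eqref{eq_split}, \eqref{eq_low} and \eqref{eq_identity}, we find
$$
|M_1(Q_0)|\leq C\big(2^{jn+2I}\epsilon^\mu+2^{I-j\nu}+2^{-I\mu}
+\epsilon^{-3}E_J\big).
$$
Let $j$ be the least integer not smaller than $2I/\nu$, and let
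$\epsilon=2^{-N_0I}$ with $N_0=(3+2n/\nu)/\mu$. The first two terms are
then $O(2^{-I})$, so that for every $I\geq0$,
$$
|M_1(Q_0)|\leq C\big(2^{-I\mu}+2^{3N_0I}E_J\big).
$$
If $E_J<1$, we choose $I$ with $2^{-I(\mu+3N_0)}$ comparable with $E_J$.
This proves the claim with $p=1+3N_0/\mu$. If $E_J\geq1$, the claim follows
from $|M(Q_0)|\leq C$.
\end{proof}

A rotation of the $(x_1,y_1)$-plane preserves the set of normalised maps,
and we may choose it so that $M(Q_0)=(|M(Q_0)|,0)$. Then $M_2(Q)$ is the
second component of $M(Q)-|Q|M(Q_0)$, where $|Q|$ is the volume of $Q$.
Therefore every normalised map satisfies
\begin{equation}\label{eq_invariant}
|M(Q_0)|^p\leq
C\Big(\sum_{Q\in\cD_J}\big|M(Q)-|Q|\,M(Q_0)\big|+2^{-J\nu}\Big).
\end{equation}

\subsection{The vanishing theorem}

With $p$ as in Proposition \ref{prop_key}, we set
$$
\kappa_n:=\frac1{4p(n+2)} .
$$
The following theorem is (R1).

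\begin{theorem}\label{thm_main}
Let $0\leq\kappa<\kappa_n$ and $\varphi\in\cC^{\alpha,\kappa}(Q_0)$. Then
$S(\eta)=0$ for every $n$-form $\eta$ on $\bH^n$.
\end{theorem}

We treat the moments first, and then pass to general forms by a Taylor
expansion. For $N\geq1$ and $0\leq k\leq N$ we have
$\log(e+2^k/r)\leq(1+N)\log(e+1/r)$. Moreover
$\varpi_\kappa(r)\leq Cr^\gamma$ for bounded $r$. So \eqref{eq_s} holds on
every $Q\in\cD_k$ with
\begin{equation}\label{eq_sk}
s=C_\varphi N^\kappa2^{-k\alpha},
\end{equation}
where $C_\varphi$ does not depend on $k$ or $N$.

\begin{lemma}\label{lem_moments}
Under the hypotheses of Theorem \ref{thm_main}, $M(Q_0)=0$.
\end{lemma}

\begin{proof}
Let $J\geq1$ and $N=J^2$. For $0\leq k\leq N$ we define
$m_k:Q_0\to\bR^2$ almost everywhere by
$$
m_k=(C_\varphi N^\kappa)^{-(n+2)}\,\frac{M(Q)}{|Q|}
\qquad\mbox{on }Q\in\cD_k .
$$
Since $M$ is additive, $(m_k)$ is a dyadic martingale. Since
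$(n+2)\alpha=n+1$, the value of $m_k$ on $Q$ is $s^{-(n+2)}M(Q)$ with $s$ as
in \eqref{eq_sk}. This is the moment vector of the normalised map
$\varphi^Q$ on $Q_0$. Hence $|m_k|\leq C$. For $k+J\leq N$, estimate
\eqref{eq_invariant} applied to $\varphi^Q$ reads
$$
|m_k|^p\leq C\Big(\frac1{|Q|}\int_Q|m_{k+J}-m_k|+2^{-J\nu}\Big)
\qquad\mbox{on }Q .
$$
We integrate over $Q_0$. As $m_0$ is the mean of $m_k$, the inequalities of
Jensen and Cauchy--Schwarz give
$$
|m_0|^p\leq C\big(\|m_{k+J}-m_k\|_{L^2}+2^{-J\nu}\big).
$$
On the other hand, martingale differences are orthogonal, so
$$
\sum_{i=0}^{J-1}\|m_{(i+1)J}-m_{iJ}\|_{L^2}^2\leq\|m_N\|_{L^2}^2\leq C .
$$
Choosing $k=iJ$ for the smallest term, we obtain $|m_0|^p\leq CJ^{-1/2}$.
This means that
$$
|M(Q_0)|\leq C\,C_\varphi^{\,n+2}\,J^{2\kappa(n+2)-\frac1{2p}} .
$$
The exponent is negative because $\kappa<\kappa_n$, and we let
$J\to\infty$.
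\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\mathcal N$ be the space of $n$-forms $\eta$ such that
$S^\varphi(\eta)=0$ for all $\varphi\in\cC^{\alpha,\kappa}(Q_0)$. It
contains the closed forms and the multiples of $\theta$ and of $\omega$. It
is invariant under left translations and symplectic automorphisms, since
these preserve the class. By Lemma \ref{lem_moments} it contains
$x_1^2\,dy$.

We claim that $P\,dy\in\mathcal N$ for every polynomial $P(z)$ of degree at
most two. By linearity and translation invariance, it is enough to take
$P=\ell^2$ with $\ell$ a linear form. If $\ell$ depends only on $y$, then
$\ell^2dy$ is closed. Otherwise the span of $y_1,\ldots,y_n$ has a basis
$\tilde y_1,\ldots,\tilde y_n$ whose Poisson brackets with $\ell$ are
$1,0,\ldots,0$. We complete $\tilde x_1=\ell$ and these forms to a system of
symplectic coordinates, in which $\ell^2dy$ is a multiple of
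$\tilde x_1^2\,d\tilde y$. This proves the claim.

Every constant $n$-form on $\bR^{2n}$ is the sum of a multiple of $\omega$
and a primitive form. The primitive $n$-forms are an irreducible
representation of the symplectic group \cite[\S17.2]{FH}, so they are
spanned by the symplectic images of $dy$. Hence $\mathcal N$ contains every
$n$-form on $\bR^{2n}$ whose coefficients have degree at most two. It also
contains $t\beta$ for each constant $n$-form $\beta$ on $\bR^{2n}$. Indeed
$\beta=d\beta_1$, where $\beta_1$ has linear coefficients, and
$$
t\beta=d(t\beta_1)-\theta\wedge\beta_1
-\tfrac12\sum_j(x_jdy_j-y_jdx_j)\wedge\beta_1 .
$$

Now let $\eta$ be arbitrary; the constants may depend on $\eta$ and
$\varphi$. Let $Q\in\cD_k$ and let $s$ be given by \eqref{eq_sk} with $N=k$,
where $k$ is so large that $s\leq1$. We write the pull-back of $\eta$ by the
left translation by $\varphi(u_Q)$ as a multiple of $\theta$ plus
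$\sum_lf_l\beta_l$. Here $(\beta_l)$ is a basis of the constant $n$-forms on
$\bR^{2n}$, and the $f_l$ are bounded in $C^3(\bB)$ uniformly in $Q$ and $k$.

By Taylor's formula, $f_l=P_l(z)+c_lt+r_l$, where $P_l$ has degree at most
two, $c_l$ is a constant, and $\|r_l\circ\delta_s\|_{C^1(\bB)}\leq Cs^3$.
Thus $\Phi_Q^*\eta$ is equal to $s^n\sum_l(r_l\circ\delta_s)\beta_l$ modulo
$\mathcal N$. The map $\varphi^Q$ is normalised and belongs to
$\cC^{\alpha,\kappa}(Q_0)$. So \eqref{eq_rescale} and \eqref{eq_flat} give
$|S_Q(\eta)|\leq Cs^{n+3}$. Summing over $Q$,
$$
|S(\eta)|\leq C2^{k(n+1)}s^{n+3}\leq Ck^{\kappa(n+3)}2^{-k\alpha},
$$
which tends to $0$ as $k\to\infty$.
\end{proof}

\subsection{Topological consequences}

In this last subsection $0\leq\kappa<\kappa_n$. The current $S$ depends only
on the boundary values of $\varphi$. Hence the Lipschitz sphere of Corollary
\ref{cor_example} has no filling of class $\cC^{\alpha,\kappa}$, and in
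particular no $\alpha$-H\"older filling. The same is true of every embedded
sphere, which gives (R2):

\begin{corollary}\label{cor_embedding}
If $\varphi\in\cC^{\alpha,\kappa}(Q_0)$, then $\varphi$ is not injective on
$\partial Q_0$. Consequently no map of class $\cC^{\alpha,\kappa}$ from a
non-empty open subset of $\bR^k$, $k\geq n+1$, to $\bH^n$ is injective.
\end{corollary}

\begin{proof}
Suppose that $\varphi$ is injective on $\partial Q_0$. Extending its inverse
continuously and smoothing, we find a smooth map $\Psi:\bH^n\to\bR^{n+1}$
with $|\Psi(\varphi(u))-u|<1/4$ on $\partial Q_0$. Let $\beta$ be an
$n$-form on $\bR^{n+1}$ which, outside the ball of radius $1/8$ about the
centre of $Q_0$, equals the normalised solid angle form about that centre.
For large $j$, the linear homotopy between $\Psi\circ\varphi_j$ and the
inclusion of $\partial Q_0$ avoids this ball. Hence $S(\Psi^*\beta)=1$,
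contrary to Theorem \ref{thm_main}. For the second statement we restrict the
map to a small $(n+1)$-dimensional cube.
\end{proof}

Finally we deduce (R3), following the route from currents to trees taken by
Z\"ust \cite{zust-tree}. By a topological tree we mean a dendrite, that is, a
compact, connected and locally connected metrisable space which contains no
simple closed curve.

\begin{corollary}\label{cor_tree}
Let $n=1$, let $E\subset\bR^k$ be compact and convex, and let
$\varphi\in\cC^{2/3,\kappa}(E)$. Then there are a topological tree
$\mathcal T$ and continuous maps $\pi:E\to\mathcal T$ and
$\bar\varphi:\mathcal T\to\bH^1$ such that $\varphi=\bar\varphi\circ\pi$.
\end{corollary}

\begin{proof}
Let $u,v\in E$ with $\varphi(u)\neq\varphi(v)$. For a polygonal path
$c:[0,1]\to E$ from $u$ to $v$, let $Z_c(\eta)$ be the Young integral of the
$1$-form $\eta$ along $\varphi\circ c$. Theorem \ref{thm_main}, applied to the
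composition of $\varphi$ with the linear homotopy between two such paths,
shows that $Z=Z_c$ does not depend on $c$. So the support of $Z$ lies in the
image of every $\varphi\circ c$. Since $Z(df)=f(\varphi(v))-f(\varphi(u))$,
this support is not contained in $\{\varphi(u),\varphi(v)\}$: take $f$ equal
to $0$ near one point and to $1$ near the other. Hence there is a third
point $w$ such that $\varphi^{-1}(w)$ meets every polygonal path from $u$ to
$v$, and therefore separates $u$ from $v$ in $E$.

We use two classical facts. The first is the Phragm\'en--Brouwer property
\cite[Chapter II]{wilder}: if a closed subset of a simply connected, locally
connected continuum separates two points, then one of its components does.
The second is the monotone-light factorisation \cite[Chapter VIII]{whyburn}:
the space $\mathcal T$ of components of fibres of $\varphi$ is a locally
connected metrisable continuum; the quotient map $\pi:E\to\mathcal T$ pulls
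connected sets back to connected sets; and the induced map $\bar\varphi$ has
totally disconnected fibres.

Together they show that any two points of $\mathcal T$ with different images
under $\bar\varphi$ are separated by a third point. A simple closed curve in
$\mathcal T$ would contain two such points, because $\bar\varphi$ cannot be
constant on it. But it remains connected when a point is removed. Hence
$\mathcal T$ contains no simple closed curve.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM}
Berdnikov, A., Guth, L. and Manin, F.,
Degrees of maps and multiscale geometry,
{\em Forum Math. Pi}, \textbf{12} (2024), paper no.~e2.

\bibitem{BHR}
de Boor, C., H\"ollig, K. and Riemenschneider, S.,
{\em Box splines},
Applied Mathematical Sciences \textbf{98}, Springer-Verlag, 1993.

\bibitem{FH}
Fulton, W. and Harris, J.,
{\em Representation theory. A first course},
Graduate Texts in Mathematics \textbf{129}, Springer-Verlag, 1991.

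\bibitem{GLPS}
Golse, F., Lions, P.-L., Perthame, B. and Sentis, R.,
Regularity of the moments of the solution of a transport equation,
{\em J. Funct. Anal.}, \textbf{76} (1988), 110--125.

\bibitem{gromov}
Gromov, M.,
Carnot--Carath\'eodory spaces seen from within,
in {\em Sub-Riemannian geometry}, Progr. Math. \textbf{144},
Birkh\"auser, 1996, 79--323.

\bibitem{HMS}
Haj{\l}asz, P., Mirra, J. and Schikorra, A.,
H\"older continuous mappings, differential forms and the Heisenberg groups,
preprint, 2025.

\bibitem{WY}
Wenger, S. and Young, R.,
Constructing H\"older maps to Carnot groups,
arXiv:1810.02700.

\bibitem{whyburn}
Whyburn, G. T.,
{\em Analytic topology},
Amer. Math. Soc. Colloq. Publ. \textbf{28}, 1942.

\bibitem{wilder}
Wilder, R. L.,
{\em Topology of manifolds},
Amer. Math. Soc. Colloq. Publ. \textbf{32}, 1949.

\bibitem{young}
Young, L. C.,
An inequality of the H\"older type, connected with Stieltjes integration,
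{\em Acta Math.}, \textbf{67} (1936), 251--282.

\bibitem{zust-forms}
Z\"ust, R.,
Integration of H\"older forms and currents in snowflake spaces,
{\em Calc. Var. Partial Differential Equations}, \textbf{40} (2011), 99--124.

\bibitem{zust-tree}
Z\"ust, R.,
Some results on maps that factor through a tree,
{\em Anal. Geom. Metr. Spaces}, \textbf{3} (2015), 73--92.

\end{thebibliography}
\end{document}
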